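\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}

\title{Local Kesten--McKay law at the logarithmic scale\\ and optimal delocalization for random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

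\begin{document}
\maketitle

\begin{abstract}
For every fixed $d\ge3$, we prove an estimate on the Green's function of the random $d$-regular graph that holds up to the spectral edges and below the scale $\log N/N$. It shows that the uniform approximation of the entries by those of tree-like graphs holds for $N\im z\gg\log N$ and fails for $N\im z\ll\log N$. Every nontrivial unit eigenvector has sup-norm of exact order $\sqrt{\log N/N}$. For $d\ge5$, or for girth at least $6$, we obtain the upper bound $(2+o(1))\sqrt{\log N/N}$, with the constant of the Gaussian Orthogonal Ensemble. The proof combines an entropy argument with a large deviation estimate for the resampled boundary of a ball.
\end{abstract}

\tableofcontents

\section{Main results I: Spectral density and eigenvectors}

\subsection{Introduction}

Let $A$ be the adjacency matrix of a uniformly chosen simple $d$-regular graph $\cG$ on $N$ vertices, with $d\ge3$ fixed, and let $H=A/\sqrt{d-1}$. Bauerschmidt, Huang and Yau \cite{BHY} proved that the Green's function $G(z)=(H-z)^{-1}$ is approximated by that of a tree-like graph when $\im z\ge(\log N)^C/N$, for large $d$ and in the bulk. Huang and Yau \cite{HY} extended this to all $d\ge3$ and to the edges. Their theorem applies for $\im z\ge(\log N)^{300}/N$, and it bounds the entries of unit eigenvectors by $C(\log N)^{150}/\sqrt N$.

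For the Gaussian Orthogonal Ensemble (GOE), the largest entry of one eigenvector is asymptotic to $\sqrt{2\log N/N}$, and that of the whole eigenbasis to $\sqrt{4\log N/N}$ \cite{Jiang}. To see these constants in the Green's function one must pass below the scale $\log N/N$. There the largest entries of $G$ diverge, and resampling the graph is no longer a small perturbation. We treat this regime by a large deviation estimate that requires no expansion of the resampled Green's function.

\paragraph{Notation.} We write $q=d-1$, $L=\log N$ and $z=E+\ii\eta$. The eigenvalues of $H$ are $\lambda_1\ge\dots\ge\lambda_N$, with real orthonormal eigenvectors $\psi_1,\dots,\psi_N$, and $\psi_1$ is constant. An eigenvector is \emph{nontrivial} if it is orthogonal to $\psi_1$. The constants $c,C>0$ depend only on $d$ and on $\eps$ where it occurs, and $N$ is large with $Nd$ even. Unmarked norms are Euclidean, $L^2$ or operator norms. The product $a\cdot b=\sum a_ib_i$ has no complex conjugation.

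\subsection{Spectral density and eigenvector delocalization}

Let $m(z)=N^{-1}\operatorname{Tr}G(z)$. Let $m_d$ and $m_{sc}$ be the Stieltjes transforms of the Kesten--McKay law $\rho_d$ and of the semicircle law, both normalized to have support $[-2,2]$.

\begin{theorem}[Local Kesten--McKay law]\label{t:av}
Fix $d\ge3$. With probability at least $1-N^{-c}$,
\begin{equation}\label{e:av}
|m(z)-m_d(z)|\le CL^{-1/8}\qquad\text{for all } |E|\le2+2/L,\quad L^{0.99}/N\le\eta\le1 .
\end{equation}
\end{theorem}

Short cycles enter the eigenvector bound through the numbers
\begin{equation}\label{e:sk}
s_k^2=\frac{1+x}{1-x}+\frac{d-2}{d}\,\frac{2kx}{(1-x)^2},\qquad x=q^{-k/2},\quad k\ge3 .
\end{equation}
They decrease in $k$, and $s_3^2<3.8$. Moreover $s_k^2<2$ if $d\ge5$, if $d=4$ and $k\ge4$, or if $d=3$ and $k\ge6$.

\begin{theorem}[Eigenvector delocalization]\label{t:deloc}
Fix $d\ge3$ and $\eps>0$, and let $\mathsf g$ be the girth of $\cG$. With probability at least $1-N^{-c}$, every unit eigenvector $\psi$ of $H$ satisfies
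\begin{equation}\label{e:deloc}
\|\psi\|_\infty\le\bigl(\max\{2,\sqrt2\,s_{\mathsf g}\}+\eps\bigr)\sqrt{\frac{\log N}{N}},
\end{equation}
and all but $N^{1-c}$ of the vectors $\psi_k$ satisfy $\|\psi_k\|_\infty\le(\sqrt2+\eps)\sqrt{\log N/N}$.
\end{theorem}

The maximum in \eqref{e:deloc} is always less than $2.76$, and it equals $2$ if $d\ge5$ or $\mathsf g\ge6$. The order of the bound is attained by every nontrivial eigenvector.

\begin{theorem}[Gaussian moments and lower bound]\label{t:lower}
Fix $d\ge3$, and let $Z$ be a standard Gaussian variable. With probability at least $1-N^{-c}$, every real nontrivial unit eigenvector $\psi$ satisfies
\[
\Bigl|\frac1N\sum_x\bigl(\sqrt N\psi(x)\bigr)^k-\E Z^k\Bigr|\le N^{-c}\,\E|Z|^k\qquad\text{for all integers }1\le k\le c\log N .
\]
In particular, $\|\psi\|_\infty\ge c'\sqrt{\log N/N}$ for some $c'=c'(d)>0$.
\end{theorem}

We do not prove lower bounds with the constants of Theorem~\ref{t:deloc}. In particular, we leave open whether short cycles really push the constant above $2$ when $d\in\{3,4\}$.

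\subsection{Related results}

For fixed $d$, Huang, McKenzie and Yau \cite{HMY} proved eigenvalue rigidity up to factors $N^{o(1)}$ and edge universality. Bulk universality was proved in \cite{OAI,HHW}; it describes the spectrum near a fixed energy on the scale $1/N$. For estimates that are uniform in the vertices and in the energy, and for sup-norms, the best earlier results known to us are those of \cite{HY}. For Wigner matrices, upper bounds with the GOE constants are due to Benigni and Lopatto \cite{BL} (for the whole eigenbasis, under a smoothness assumption); see also \cite{Osman}.

The Gaussian wave model for eigenvectors of regular graphs is due to Elon \cite{Elon}. Backhausz and Szegedy \cite{BS} proved convergence to a Gaussian wave with some variance in $[0,1]$, using an entropy inequality and a heat flow. Variance one was obtained for edge eigenvectors by He, Huang and Yau \cite{HHY}, and in the bulk by He, Huang and Wang \cite{HHW}. The latter paper makes \cite{BS} quantitative for fourth moments, through an expansion of the entropy at high noise and a coercivity estimate on the fourth Wiener chaos. Section~\ref{s:gauss} has the same scheme. What it adds is a coercivity estimate that is uniform over all chaoses and up to the edges, which gives moments of growing order.

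The resampling of the boundary of a ball in Section~\ref{s:resample} is that of \cite{BHY}, which builds on \cite{BKY}. We use the results of \cite{HY} as an input.

\section{Main results II: Local approximation of the Green's function}

\subsection{Tree-like graphs}

Fix a sufficiently small $\mathfrak c\in(0,1/10)$, and set $R=(\mathfrak c/4)\log_qN$. A cycle is \emph{short} if its length is at most $2R+1$. Let $\bar\Omega$ be the set of graphs that have at most $N^{2\mathfrak c/3}$ short cycles, any two of them at distance greater than $2R$. By the usual subgraph counts in the configuration model \cite{Wormald}, the expected number of short cycles is $O(q^{2R})$, and the expected number of pairs within distance $2R$ is $O(L^Cq^{6R}/N)$. Hence $\P(\bar\Omega)\ge1-N^{-c}$. On $\bar\Omega$, each ball of radius $R$ contains at most one cycle, and at most $N^{\mathfrak c}$ of these balls contain a cycle.

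Set $\zeta=-m_{sc}/\sqrt q$. Then $|\zeta|\le q^{-1/2}$,
\[
\sqrt q\,z=q\zeta+\zeta^{-1},\qquad m_d=\frac{m_{sc}}{1-\zeta^2},
\]
and the Green's function of the $d$-regular tree is $m_d\zeta^{\dist(i,j)}$. Let $A^{(n)}_{ij}$ be the number of non-backtracking walks of length $n$ from $i$ to $j$. Define
\[
P_{ij}=m_d\sum_{n\le R/100}A^{(n)}_{ij}\zeta^n,\qquad
\sigma_i^2=\sum_{n\le R/100}A^{(n)}_{ii}\,\Xi(n),\qquad
\Xi(n)=q^{-n/2}\Bigl(1+\frac{d-2}{d}\,n\Bigr).
\]
A graph with at most one cycle has at most two non-backtracking walks with given length and endpoints. Thus $|P_{ij}|\le C$ on $\bar\Omega$. By the covering formula of \cite[Section~5]{BHY}, $P_{ij}$ agrees up to $O(N^{-c})$ with the Green's function of the tree extension of the $R/100$-neighborhood of $\{i,j\}$.

We have $\sigma_i=1$ unless $i$ is near a short cycle. If that cycle has length $k$ and is at distance $p$, the nontrivial closed non-backtracking walks at $i$ have lengths $2p+jk$, $j\ge1$. Since $\Xi$ decreases,
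\begin{equation}\label{e:sigma}
1\le\sigma_i^2\le1+2\sum_{j\ge1}\Xi(2p+jk)\le1+2\sum_{j\ge1}\Xi(jk)=s_k^2 .
\end{equation}

\subsection{Main result}

Let
\[
\delta=10^{-5},\qquad \ell=\lfloor\tfrac12\log_qL\rfloor,\qquad
\mathcal D=\{E+\ii\eta:\ |E|\le2+1/L,\ L^{1-\delta}/N\le\eta\le1\}.
\]

\begin{theorem}\label{t:main}
Fix $d\ge3$ and $\eps>0$.

\smallskip\noindent
(i) With probability at least $1-N^{-c}$, for all $z\in\mathcal D$ and all vertices $i,j$,
\begin{equation}\label{e:main}
|G_{ij}-P_{ij}|\le\sigma_i\sqrt{(K_{ij}+\eps)\,\frac{\log N\,\im G_{jj}}{N\eta}}+L^{-\delta},
\end{equation}
where $K_{ii}=4$ and $K_{ij}=6$ for $i\ne j$.

\smallskip\noindent
(ii) Let $z\in\mathcal D$ and $t\in[1/4,10]$, let $i,j$ be vertices, and let $\cF$ be an event determined by the ball of radius $\ell$ around $i$. The probability that $\bar\Omega\cap\cF$ holds and
\begin{equation}\label{e:tail}
|G_{ij}-P_{ij}|>(\sigma_i+\eps)\sqrt{\frac{2t\log N\,\im G_{jj}}{N\eta}}+L^{-2\delta}
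\end{equation}
is at most $N^{-t+\eps}\P(\cF)+N^{-7}$.
\end{theorem}

\subsection{Interpretation; proofs of Theorems~\ref{t:deloc} and \ref{t:lower}}

Since $P$ is bounded, \eqref{e:main} implies
\[
\max_{i,j}|G_{ij}-P_{ij}|\le C\Bigl(\sqrt{\frac{L}{N\eta}}+\frac{L}{N\eta}+L^{-\delta}\Bigr).
\]
In the other direction, Theorem~\ref{t:lower} gives $\max_i\im G_{ii}(\lambda_k+\ii\eta)\ge cL/(N\eta)$ for all $k\ge2$ and $\eta>0$. Thus $\log N/N$ is the threshold for the uniform entrywise law. For $\eta\ge L^{300}/N$, the error term of \cite{HY} is smaller than ours; the content of Theorem~\ref{t:main} lies below that scale.

\begin{proof}[Proof of Theorem~\ref{t:deloc}]
We work on the set $\Omega$ of Section~\ref{s:outline}, and may assume that $\eps$ is small and $\psi$ is nontrivial. Consider the $O(N)$ points $z\in\mathcal D$ with $NE\in\mathbb Z$ and $N\eta=L^{1-\delta}$. By \eqref{e:rigid}, the eigenvalue of $\psi$ is within $1/N$ of one such $E$. At this point, $y=N\eta\im G_{ii}$ satisfies $y\ge(1-o(1))N|\psi(i)|^2$. If \eqref{e:tail} fails for $j=i$, then $y\le CL^{1-\delta}+(\sigma_i+\eps)\sqrt{2tLy}$, so
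\[
N|\psi(i)|^2\le\bigl(2t(\sigma_i+\eps)^2+o(1)\bigr)L .
\]
Let $\cF_i$ be the event that the ball of radius $r_\eps$ around $i$ contains a cycle. By \eqref{e:sigma}, we can fix $r_\eps$ so that $\sigma_i\le1+\eps$ off $\cF_i$. On $\cF_i$ we have $\sigma_i\le s_{\mathsf g}$, and $\P(\cF_i)\le C/N$.

Apply Theorem~\ref{t:main}(ii) with $t=2+2\eps$ off $\cF_i$ and $t=1+2\eps$ on $\cF_i$. The union over $i$ and $z$ has probability $O(N^{-\eps})$, which proves \eqref{e:deloc} after renaming $\eps$.

For the second claim, take $t=1+2\eps$ off $\cF_i$ and $t=1/4$ on $\cF_i$, and recall that $s_{\mathsf g}^2<3.8$. The expected number of points $z$ at which \eqref{e:tail} holds for some $i=j$ is $O(N^{1-\eps})$. Each accounts for at most $CL^{300}$ eigenvalues, by \eqref{e:HY}. Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Let $X=\sqrt N\psi(x)$ for a uniform vertex $x$. By Theorem~\ref{t:deloc}, $X^2\le8L$. Let $\Lambda\ge1$ be minimal with $\E e^{X^2/\Lambda^2}\le2$; then $\Lambda\le C\sup_{k\text{ even}}\|X\|_k/\sqrt k$. By \eqref{e:rigid} and Proposition~\ref{p:gauss} below,
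\[
|\E X^k-\E Z^k|\le(C\Lambda\sqrt k)^kN^{-c_1}.
\]
Hence $\|X\|_k\le2\sqrt k$ for even $k\le c_1L/\log(C\Lambda)$. For larger $k$ we use $\|X\|_k\le\sqrt{8L}$. Together these give $\Lambda\le C\sqrt{\log(C\Lambda)}$, so $\Lambda\le C$. The displayed bound is now the moment estimate. The lower bound follows from $\|X\|_\infty\ge\|X\|_k$, with $k$ the largest even integer below $cL$.
\end{proof}

\section{Proof outline and main ideas}\label{s:outline}

\subsection{Input}

We use the following consequence of \cite[Theorems~1.2 and 4.2]{HY}. The second of these is restated with the exponents used here in \cite[Section~3.3]{HYnotes}.

\begin{theorem}[Huang--Yau]\label{t:HY}
There is $c_0\in(0,1/2)$ such that all graphs in $\bar\Omega$, except for a set of probability $O(N^{-100})$, satisfy
\begin{gather}
|\lambda_k-\lambda_k^{\rm cl}|\le N^{-c_0}\quad(2\le k\le N),\qquad\text{where }\lambda_k^{\rm cl}\in[-2,2],\ \ \rho_d([\lambda_k^{\rm cl},2])=k/N,\label{e:rigid}\\
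|m-m_d|+\max_{i,j}|G_{ij}-P_{ij}|\le L^{-20}\qquad\text{for }|E|\le2+2/L,\quad L^{300}/N\le\eta\le1.\label{e:HY}
\end{gather}
\end{theorem}

Let $\Omega\subset\bar\Omega$ be the set on which \eqref{e:rigid}, \eqref{e:HY} and the counting bound of Lemma~\ref{l:count} hold, so that $\P(\bar\Omega\setminus\Omega)=O(N^{-100})$. On $\Omega$ we have $N\psi_k(x)^2\le CL^{300}$ for all $k$ and $x$.

\subsection{Switchings}

Let $(l_\alpha,y_\alpha)$, $\alpha\le\mu$, be oriented edges with distinct underlying edges, where $\mu\le L$. Call a tuple of oriented edges $(a_\alpha,x_\alpha)$, $\alpha\le\mu$, \emph{generic} if these edges are at distance greater than $4R$ from each other, from all $l_\beta,y_\beta$, and from all short cycles. On $\bar\Omega$, independent uniform edges are generic with probability $1-O(N^{-1/2})$. The switched graph $\cG'$ is obtained by the replacements
\begin{equation}\label{e:switch}
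\{l_\alpha,y_\alpha\},\{a_\alpha,x_\alpha\}\longrightarrow\{l_\alpha,a_\alpha\},\{x_\alpha,y_\alpha\}.
\end{equation}

\begin{lemma}\label{l:switch}
If $\cG\in\bar\Omega$ and the tuple is generic, then $\cG'\in\bar\Omega$.
\end{lemma}

\begin{proof}
The graph $\cG'$ is simple. Suppose that a short cycle of $\cG'$ uses a new edge. Follow it from the endpoint $a_\alpha$ or $x_\alpha$ along old edges until the next new edge. By genericity we arrive at the other one of $a_\alpha,x_\alpha$. Then $\{a_\alpha,x_\alpha\}$ lies on a short cycle of $\cG$, a contradiction. For the same reason, no path of length at most $2R$ between two short cycles uses a new edge.
\end{proof}

\subsection{Structure of the proof}

In Section~\ref{s:gauss} we show that every approximate eigenvector with polylogarithmic entries, evaluated on a random edge, has Gaussian moments up to order $L^{1-o(1)}$. In Section~\ref{s:window} we deduce tail bounds for the eigenvectors in a spectral window, and prove Theorem~\ref{t:av}.

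These tail bounds reach only probabilities $N^{-o(1)}$, while a union bound over vertices and energies needs $N^{-2}$. However, a large value at a vertex requires a coherent incoming wave on the roughly $\sqrt L$ boundary edges of the ball of radius $\ell$, and each of these edges deviates only moderately. In Section~\ref{s:ld} we show that, on independent random edges, such a wave is at most as likely as in a Gaussian model, where its cost is given by a ratio of determinants. In Section~\ref{s:resample} we make the boundary edges independent by switching.

\section{Gaussian moments of approximate eigenvectors}\label{s:gauss}

In this section $E\in[-2,2]$ and $\zeta=\zeta(E+\ii0)$, so that $|\zeta|^2=1/q$ and $2\re\zeta=E/\sqrt q$. Set
\[
\rho=\frac{E\sqrt q}{d},\qquad \Sigma=\begin{pmatrix}1&\rho\\ \rho&1\end{pmatrix},\qquad |\rho|\le\frac{2\sqrt q}{d}<1 .
\]
The \emph{star} of a function $\phi$ on the vertices is $X=(X_0,\dots,X_d)$, the values of $\phi$ at a uniform vertex and at its neighbors in uniformly random order. We write $X_e=(X_0,X_1)$.

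\begin{proposition}\label{p:gauss}
There is $c_1>0$ such that the following holds for $\cG\in\Omega$, $E\in[-2,2]$, $r\in\{1,2\}$ and $1\le\Lambda\le L^{400}$. Suppose that the $\R^r$-valued function $\phi$ satisfies
\[
\sum_x\phi(x)=0,\quad \frac1N\sum_x\phi(x)\phi(x)^T=I,\quad \frac1N\sum_xe^{|\phi(x)|^2/\Lambda^2}\le2,\quad \|(H-E)\phi\|\le4N^{1/2-c_0}.
\]
Let $Z_e$ be centered Gaussian with covariance $\Sigma\otimes I_r$. Then every monomial $F$ of degree $k\ge1$ satisfies
\[
|\E F(X_e)-\E F(Z_e)|\le(C\Lambda\sqrt k)^kN^{-c_1}.
\]
\end{proposition}

We write $\Ent$ for Shannon or differential entropy. For a random star $Y$, set
\[
\mathsf B(Y)=\Ent(Y)-\tfrac d2\Ent(Y_e).
\]
For Wiener chaos, Mehler's formula and hypercontractivity we refer to \cite{Janson}.

\subsection{The Gaussian star}

We describe the case $r=1$. For $r=2$, all spaces are tensored with $\R^2$, and $\partial_\alpha$ denotes the pair of derivatives in the two components.

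Let $\res(x)=q^{-1/2}\sum_{i=1}^dx_i-Ex_0$ and $\mathcal S=\ker(\res)\subset\R^{d+1}$. The Gaussian star $Z\in\mathcal S$ is defined as follows: $Z_0$ is standard, and the variables $Z_i-\rho Z_0$ are independent of $Z_0$, with variance $1-\rho^2$ and pairwise correlation $-1/q$. Give $\mathcal S$ and $\R^2$ the Euclidean structures in which $Z$ and $Z_e$ are standard. Let $\pi_ix=(x_0,x_i)$, and let $J$ exchange the two coordinates of $\R^2$. Then $\pi_i\pi_i^*=I$ and $J$ is orthogonal.

Computing covariances gives, for $i\ne j$ in $\{1,\dots,d\}$,
\[
\E(Z_i-\zeta Z_0)\overline{(Z_j-\zeta Z_0)}=0,\qquad \E(Z_1-\zeta Z_0)\overline{(Z_0-\zeta Z_1)}=0 .
\]
Also, $x_0-\zeta x_1=\zeta\sum_{j\ge2}(x_j-\zeta x_0)$ on $\mathcal S$. Let $\alpha\in\C^2$ be the unit vector that represents a positive multiple of the functional $x_1-\zeta x_0$ under the bilinear extension of the inner product, and let $\alpha_i=\pi_i^*\alpha$. The three identities say that
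\begin{equation}\label{e:frame}
(\alpha_i)_{i=1}^d\text{ and }(\alpha,J\alpha)\text{ are unitary bases of }\mathcal S\otimes\C\text{ and }\C^2,\qquad \pi_1^*J\alpha=\zeta\sum_{j\ge2}\alpha_j .
\end{equation}
The contraction $\Gamma=\pi_1\pi_2^*$ maps $(x_0,x_1)$ to $(x_0,(\sqrt qEx_0-x_1)/q)$. So $J\Gamma$ has eigenvalues $\zeta,\bar\zeta$, and uniformly in $E$,
\begin{equation}\label{e:transfer}
\|(J\Gamma)^n\|\le\min\{1,Cnq^{-n/2}\}\qquad(n\ge1).
\end{equation}

\begin{lemma}\label{l:gap}
Let $p$ be a real element of the $k$-th Wiener chaos over $\mathcal S$, $k\ge3$, that is symmetric in $x_1,\dots,x_d$. Define $\bar p$ by $\bar p\circ\pi_1=\E[p\,|\,\pi_1]$. Then, with $C$ independent of $k$ and $E$,
\[
\|p\|^2\le C\bigl(\|p\|^2-\tfrac d2\|\bar p\|^2\bigr)+C^2\|\bar p-\bar p\circ J\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\beta=\|\bar p-\bar p\circ J\|$, $u=\partial_\alpha\bar p$ and $u'=\partial_{J\alpha}\bar p$, so that $\|u'-u\circ J\|\le\sqrt k\beta$. Write $\partial_{\alpha_i}p=u\circ\pi_i+v_i$. Then $\E[v_i\,|\,\pi_i]=0$. With $V^2=\sum_i\|v_i\|^2$, \eqref{e:frame} gives
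\[
k\|p\|^2=d\|u\|^2+V^2,\qquad k\|\bar p\|^2=\|u\|^2+\|u'\|^2 .
\]
Consequently
\begin{equation}\label{e:V}
V^2=k\bigl(\|p\|^2-\tfrac d2\|\bar p\|^2\bigr)+O(k\beta\|p\|).
\end{equation}
By the last identity in \eqref{e:frame}, $u'\circ\pi_1=\zeta\sum_{j\ge2}\E[u\circ\pi_j+v_j\,|\,\pi_1]$. Identify the $(k-1)$-th chaos with symmetric tensors. The conditional expectation then acts on $u$ as $\Gamma^{\otimes(k-1)}$, and we obtain
\[
\|u-Tu\|\le C(V+\sqrt k\beta),\qquad T=q\zeta\,(J\Gamma)^{\otimes(k-1)} .
\]
We have $\|T\|\le\sqrt q$. Since $k-1\ge2$, \eqref{e:transfer} gives $\|T^n\|\le Cn^2q^{-n/2}\le1/2$ for some $n=n(d)$. Hence $\|u\|\le C(V+\sqrt k\beta)$, and so $k\|p\|^2\le C(V^2+k\beta^2)$. Insert \eqref{e:V} and absorb the term $\beta\|p\|$.
\end{proof}

\subsection{The entropy inequality}

The next lemma is the star--edge inequality used in \cite{BS}, in a counting form.

\begin{lemma}\label{l:count}
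With probability $1-O(e^{-\sqrt N})$, the following holds for every random star $Y$ over a fixed set of $\lfloor N^{1/(2d+2)}\rfloor$ colors. The number of vertex colorings whose star has the law of $Y$ is at most $\exp(N\mathsf B(Y)+N^{2/3})$.
\end{lemma}

\begin{proof}
We may use the configuration model, which is simple with probability bounded below. A coloring gives each vertex a word of $d+1$ colors, listing its own color and those across its half-edges. There are at most $(N+1)^{\sqrt N}$ empirical laws of words. If such a law has symmetrization $Y$, at most $e^{N\Ent(Y)}$ assignments of words realize it, by concavity of entropy. Put $n_{ab}=Nd\,\P(Y_e=(a,b))$. The random matching is compatible with a given assignment with probability zero or
\[
\frac{\prod_{a<b}n_{ab}!\prod_a(n_{aa}-1)!!}{(Nd-1)!!}\le\exp\Bigl(-\frac{Nd}2\Ent(Y_e)+C\sqrt NL\Bigr).
\]
Markov's inequality and a union bound finish the proof.
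\end{proof}

Let $\Pi:\R^{d+1}\to\mathcal S$ subtract $\sqrt q\res(x)/d$ from each of $x_1,\dots,x_d$. Entropies on $\mathcal S$ are computed in the coordinates $x_0,\dots,x_{d-1}$. For the rest of this section, $\eta=N^{-c_2}$ with $c_2=\min\{c_0/4,1/(20d+20)\}$.

\begin{lemma}\label{l:ent}
Under the assumptions of Proposition~\ref{p:gauss}, $X'=\Pi X$ satisfies, for all $t\ge1$,
\[
\Ent(X'+\sqrt tZ)-\tfrac d2\Ent(X'_e+\sqrt tZ_e)\ge\Ent(Z)-\tfrac d2\Ent(Z_e)-C\eta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the constant.} Differentiating and comparing at infinity shows that
\[
\int\log(z-x)\,\rho_d(dx)=-\log(\sqrt q\,\zeta(z))-\tfrac{d-2}2\log(1-\zeta(z)^2).
\]
So $U:=\int\log|x-E|\,\rho_d(dx)=-\frac{d-2}2\log|1-\zeta^2|$. For $r=1$, the covariance matrix of $(Z_0,\dots,Z_{d-1})$ has determinant $(1-\rho^2)^q(d/q)^{d-2}/q$. Since $|1-\zeta^2|^2=(1-\rho^2)d^2/q^2$, we obtain
\begin{equation}\label{e:const}
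\Ent(Z)-\tfrac d2\Ent(Z_e)+\tfrac r2\log q=-rU .
\end{equation}

\emph{Step 2: a volume bound.} Let $z=E+\ii\eta$ and $\tau=\eta^2$. By \eqref{e:rigid}, $N^{-1}\log|\det(H-z)|\le U+C\eta$. So the ellipsoid
\[
\{\Phi\in\R^{rN}:\|(H-z)(\Phi-\phi)\|\le\tau\sqrt{rN}\}
\]
has volume at least $\exp(N[\frac r2\log(2\pi e\tau^2)-rU-C\eta])$. Its semi-axes are at most $\eta\sqrt{rN}$. Under the uniform measure on it, a coordinate of $\Phi-\phi$ exceeds $1$ in modulus with probability at most $2e^{-c/\eta^2}$. Keep the part where no coordinate does, which has at least half the volume, and round it to the lattice $\eta^4\mathbb Z^{rN}$.

As $|\phi|\le\Lambda\sqrt{2L}$, the lattice points obtained are colorings with at most $(CL^{401}\eta^{-4})^2\le N^{1/(2d+2)}$ colors. Their number is at least $\eta^{-4rN}/2$ times the volume. Choose the most frequent star law among them and apply Lemma~\ref{l:count}. Then add independent uniform noise from $[-\eta^4/2,\eta^4/2]$ to each coordinate of this star, which changes $\mathsf B$ by $r\log\eta^4$. The result is a star $Y$ with bounded density, exchangeable leaves and symmetric edge marginal, such that
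\begin{equation}\label{e:Y}
\mathsf B(Y)\ge\tfrac r2\log(2\pi e\tau^2)-rU-C\eta,\qquad \|Y-X\|_2\le C\eta,\qquad \E|\res Y|^2\le r\tau^2(1+C\eta).
\end{equation}
For the last bound, we used $\|(H-E)v\|\le\|(H-z)v\|$ and $N^{-c_0}\le\eta^4$.

\emph{Step 3: heat flow, as in \cite{BS}.} Let $f$ and $f_e$ be the densities of $Y+\sqrt tZ$ and of its edge marginal. The conditional expectation of $\partial_{\alpha_i}\log f$ given the $i$-th edge is $\partial_\alpha\log f_e$. By \eqref{e:frame} and the symmetry of $f_e$,
\[
\E|\nabla_{\mathcal S}\log f|^2=\sum_i\E|\partial_{\alpha_i}\log f|^2\ge d\,\E|\partial_\alpha\log f_e|^2=\tfrac d2\,\E|\nabla\log f_e|^2 .
\]
De Bruijn's identity, applied on each level set of $\res$, now gives $\mathsf B(Y+\sqrt tZ)\ge\mathsf B(Y)$. By a change of variables and subadditivity,
\[
\Ent(Y+\sqrt tZ)\le\Ent(\Pi Y+\sqrt tZ)+\Ent(\res Y)+\tfrac r2\log q ,
\]
and $\Ent(\res Y)\le\frac r2\log(2\pi e\tau^2)+C\eta$ by \eqref{e:Y}. With \eqref{e:const}, this proves the lemma with $\Pi Y$ and $Y_e$ in place of $X'$ and $X'_e$.

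\emph{Step 4: return to $X'$.} These variables differ by $O(\eta)$ in $L^2$, and we use the continuity of smoothed entropy (cf.\ \cite{PW}). If $f$ is the density of $V+\sqrt tZ$ with $t\ge1$, then $\nabla^2\log f\ge-I$ and the Fisher information is at most the dimension. Therefore
\begin{align*}
\Ent(V'+\sqrt tZ)-\Ent(V+\sqrt tZ)&\le\E\bigl[\log f(V+\sqrt tZ)-\log f(V'+\sqrt tZ)\bigr]\\
&\le C\|V-V'\|_2+\|V-V'\|_2^2 .
\end{align*}
Apply this to the star and to the edge.
\end{proof}

\subsection{Proof of Proposition~\ref{p:gauss}}

The variable $X'$ has mean zero, and its covariance is that of $Z$ up to $O(\eta)$. This follows from the normalization of $\phi$, exchangeability of the leaves, and $\|\res X\|_2\le C\eta$. H\"older's inequality gives $\E\exp(c|X|^2/\Lambda^2)\le2$.

Let $\mathsf h_{\mathbf n}$ be the orthonormal Hermite polynomials. Mehler's formula gives $|\mathsf h_{\mathbf n}(x)|\le Cs^{-|\mathbf n|/2}e^{s|x|^2/2}$ for $0<s\le1/2$. Take $s=c/\Lambda^2$ and apply this to $\mathsf h_{\mathbf n}$ and to its derivatives. For $|\mathbf n|=k\ge1$ we obtain
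\begin{equation}\label{e:herm}
|\E\mathsf h_{\mathbf n}(X')|\le(C\Lambda)^k,\qquad |\E\mathsf h_{\mathbf n}(X'_e)-\E\mathsf h_{\mathbf n}(X_e)|\le(C\Lambda)^k\eta .
\end{equation}

Let $\varrho=\eps_1/\Lambda$ for a small constant $\eps_1$. The density of $W=\varrho X'+\sqrt{1-\varrho^2}Z$ with respect to the law of $Z$ is $1+g$, where
\[
g=\sum_{k\ge1}p_k,\qquad p_k=\varrho^k\sum_{|\mathbf n|=k}\E[\mathsf h_{\mathbf n}(X')]\,\mathsf h_{\mathbf n},\qquad \|p_k\|\le(C\eps_1)^k,\qquad \|p_1\|+\|p_2\|\le C\eta .
\]
The relative density of $W_e$ is $1+\bar g$. Since $X_e$ is symmetric, \eqref{e:herm} gives $\|\bar g-\bar g\circ J\|\le C\eta$. By hypercontractivity,
\[
\|\bar g\|_3\le\|g\|_3\le\sum_k2^{k/2}\|p_k\|\le\|g\|^{2/3}\sum_k2^{k/2}(C\eps_1)^{k/3}\le C\eps_1^{1/3}\|g\|^{2/3}.
\]
The left side of Lemma~\ref{l:ent} is invariant under dilations. As second moments match up to $O(\eta)$, that lemma says
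\[
\E(1+g)\log(1+g)\le\tfrac d2\,\E(1+\bar g)\log(1+\bar g)+C\eta
\]
under the Gaussian law. Since $|(1+x)\log(1+x)-x-x^2/2|\le|x|^3$ for $x\ge-1$, it follows that
\[
\|g\|^2-\tfrac d2\|\bar g\|^2\le C\eps_1\|g\|^2+C\eta .
\]
Summing Lemma~\ref{l:gap} over $k\ge3$ gives $\|g\|^2\le C\eps_1\|g\|^2+C\eta$. For small $\eps_1$, therefore, $\|\bar g\|\le\|g\|\le C\sqrt\eta$. With \eqref{e:herm}, this yields $|\E\mathsf h_{\mathbf n}(X_e)|\le(C\Lambda)^{|\mathbf n|}\sqrt\eta$ for $\mathbf n\ne0$. A monomial of degree $k$ has Gaussian $L^2$ norm at most $(C\sqrt k)^k$, and its Hermite expansion proves the proposition with $c_1=c_2/2$. \qed

\section{Spectral windows and the spectral density}\label{s:window}

\subsection{Eigenvectors on a random edge}

Fix $\cG\in\Omega$ and $z$ with $|E|\le2+2/L$ and $L^{0.99}\le\gamma:=N\eta\le L^{300}$. Let $E_*$ be the point of $[-2,2]$ nearest to $E$, and let $\Sigma$ be the matrix of Section~\ref{s:gauss} at $E_*$. Set
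\[
\gamma_0=L^{1-\delta},\qquad \xi_j=N(\lambda_j-E),\qquad \cJ=\{j:|\xi_j|\le L^{330}\},\qquad
\Psi_j(e)=\sqrt N\begin{pmatrix}\psi_j(x)\\ \psi_j(y)\end{pmatrix}
\]
for an oriented edge $e=(x,y)$. By Theorem~\ref{t:HY}, $|\cJ|\le CL^{330}$, and $|\lambda_j-E_*|\le2N^{-c_0}$ for $j\in\cJ$. We compare $\Psi(e)=(\Psi_j(e))_{j\in\cJ}$ with an array $Z=(Z_j)_{j\in\cJ}$ of independent $\mathcal N(0,\Sigma)$ vectors. For an array $g$ of two-dimensional vectors, put $|g|_\Sigma^2=\sum g_j^*\Sigma g_j$.

\begin{lemma}\label{l:tails}
Let $e,e'$ be independent uniform oriented edges. For real $g$ and $0\le s\le\sqrt{\gamma_0}$,
\begin{equation}\label{e:T1}
\P\bigl(|g\cdot\Psi(e)|>s|g|_\Sigma\bigr)\le Ce^{-s^2/2}.
\end{equation}
For $a\in\C^{\cJ}$ and $1\le p\le\gamma_0$, with probability at least $1-e^{-p}$,
\begin{equation}\label{e:T2}
\Bigl\|\sum_ja_j\bigl(\Psi_j(e)\Psi_j(e)^T-\Sigma\bigr)\Bigr\|+\Bigl\|\sum_ja_j\Psi_j(e)\Psi_j(e')^T\Bigr\|\le C\bigl(\sqrt p\,\|a\|_2+p\|a\|_\infty\bigr).
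\end{equation}
\end{lemma}

\begin{proof}
Consider a monomial of degree $k\le4\gamma_0$ in the coordinates of $\Psi(e)$. By polarization, it is a combination, with total weight at most one, of terms $\phi_1(x)^{k_1}\phi_2(y)^{k_2}$. Here $\phi_1,\phi_2$ are signed sums of at most $k$ vectors $\sqrt N\psi_j$, $j\in\cJ$. Expand them in an orthogonal basis of their span consisting of vectors of norm $\sqrt N$. This basis has entries at most $CL^{315}$, so Proposition~\ref{p:gauss} applies to it. Since $L^{C\gamma_0}=N^{o(1)}$, the monomial has its Gaussian expectation up to $N^{-c}$.

The same is then true for any polynomial of degree at most $4\gamma_0$ whose coefficients have total size $L^{O(\gamma_0)}$. Normalize $|g|_\Sigma=\|a\|_2=1$. For integers $n\le\gamma_0$ we get $\E(g\cdot\Psi)^{2n}\le2(2n-1)!!\le3(2n/e)^n$, and $n=\lfloor s^2/2\rfloor$ gives \eqref{e:T1}. Likewise, \eqref{e:T2} follows from the standard bound $C(\sqrt n\|a\|_2+n\|a\|_\infty)$ for the $L^{2n}$ norms of the Gaussian quadratic forms.
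\end{proof}

Define the weights
\[
f_j^0=\frac1{\xi_j-\ii\gamma},\qquad f_j=\mathbf 1_{j\in\cJ}\Bigl(\frac1{\xi_j-\ii\gamma}-\frac1{\xi_j-\ii L^{300}}\Bigr).
\]
They satisfy $|f_j|\le|f_j^0|\le1/\gamma$ and $\sum_{j=1}^N|f_j^0|^2=\im m/\gamma$. For all vertices $x,y$,
\begin{equation}\label{e:decomp}
G_{xy}(z)=P_{xy}(z)+\sum_jf_j\,N\psi_j(x)\psi_j(y)+O(L^{-19}).
\end{equation}
To see this, apply \eqref{e:HY} at $z_0=E+\ii L^{300}/N$, and note that $P$ is $\frac12$-H\"older in $z$. In the spectral expansion of $G(z)-G(z_0)$, the terms with $j\notin\cJ$ have weights at most $L^{300}/\xi_j^2$. They contribute at most $2L^{-30}\max_x\im G_{xx}(E+\ii L^{330}/N)\le CL^{-30}$.

On an edge at distance greater than $R$ from the short cycles, $P$ restricts to
\[
P_e=m_d\begin{pmatrix}1&\zeta\\ \zeta&1\end{pmatrix}.
\]

\subsection{Proof of Theorem~\ref{t:av}}

By \eqref{e:HY} we may assume $\gamma\le L^{300}$. The average of $G|_e$ over oriented edges is the matrix $\bar G$ with diagonal entries $m$ and off-diagonal entries $m_1=\sqrt q(1+zm)/d$. Set
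\[
\mathcal R=m^2-m_1^2+\sqrt q\,m_1,\qquad \mathcal V=\frac{|\mathcal R|}{(1+|m|)^2}.
\]
Call a pair of oriented edges \emph{typical} if the restriction of $G$ to their four endpoints is within $L^{-1/4}(1+|m|)$ of $\bar G\oplus\bar G$. By \eqref{e:decomp} and \eqref{e:T2} with $p=L^{1/3}$, the proportion of atypical pairs in a graph of $\Omega$ is at most $Ce^{-L^{1/3}}$.

Switch a generic pair as in \eqref{e:switch}. By interlacing, $m$ changes by $O(1/\gamma)$, and hence so does $\mathcal V$. Let $M,M'$ be the adjacency matrices of the old and new matchings on the four vertices. They commute and have square $I$, so
\[
(m+m_1M)(M'-M)(m+m_1M')=(m^2-m_1^2)(M'-M).
\]
On the four vertices, the resolvent identity reads $G-G'=q^{-1/2}G(M'-M)G'$. If the old pair is typical in $\cG$ and the new pair is typical in $\cG'$, it follows that $\mathcal V(\cG)<C_1L^{-1/4}$.

Let $\mathcal B_u=\{\cG\in\Omega:\mathcal V\ge u\}$ with $u\ge C_1L^{-1/4}$. For $\cG\in\mathcal B_u$, at least half of all pairs are generic and typical. Switching such a pair gives a graph of $\bar\Omega$ together with an atypical pair, and this map is injective. Therefore
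\[
\tfrac12\P(\mathcal B_u)\le Ce^{-L^{1/3}}\,\P(\mathcal B_{u-C/\gamma})+\P(\bar\Omega\setminus\Omega).
\]
Starting from $u=2C_1L^{-1/4}$, we can iterate $c\gamma L^{-1/4}\ge cL^{0.74}$ times. This gives $\P(\mathcal B_u)=O(N^{-100})$.

As a quadratic polynomial in $m$, $\mathcal R$ has leading coefficient $1-qz^2/d^2$, which is bounded away from zero. Its roots are $m_d$ and the number obtained by replacing $m_{sc}$ with $1/m_{sc}$ in the formula for $m_d$. Since $|m_{sc}|=1-O(L^{-1/2})$, the second root is $\overline{m_d}+O(L^{-1/2})$. Also $|m-\overline{m_d}|\ge|m-m_d|$, as $\im m>0$. Thus $\mathcal V\le CL^{-1/4}$ implies that $m$ is bounded and $|m-m_d|\le CL^{-1/8}$.

Let $\Omega'$ be the subset of $\Omega$ on which \eqref{e:av} holds. A union bound over a grid of mesh $N^{-3}$ gives
\begin{equation}\label{e:Omegap}
\P(\bar\Omega\setminus\Omega')\le N^{-50},
\end{equation}
which proves the theorem. \qed

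\medskip
On $\Omega'$, at most $Cs$ indices satisfy $|\xi_j|\le s$, for each $s\ge L^{0.99}$. With \eqref{e:av}, this gives
\begin{equation}\label{e:f}
\|f\|_1\le C\log L,\qquad \|f^0\|_2^2\le C/\gamma,\qquad \|f-f^0\|_2^2\le CL^{-300},\qquad \Bigl|\sum_jf_j\Bigr|\le CL^{-1/8}.
\end{equation}

\section{Large deviations on independent edges}\label{s:ld}

For $e=(x,y)$ and $s\in\C^2$, write $\phi(e)=(\phi(x),\phi(y))^T$ and $s\cdot\delta_e=s_1\delta_x+s_2\delta_y$. If $\phi$ has a source $s$ on the edge $e$, then $\phi(e)-P_es$ is the part of $\phi$ that arrives from the rest of the graph. The next proposition bounds it simultaneously for all sources.

\begin{proposition}\label{p:ld}
Let $\cG\in\Omega'$, let $z\in\mathcal D$ with $N\eta\le L^{300}$, and let $L/4\le h\le10L$ and $\kappa\in\{1/400,1/5\}$. Let $\mathbb U$ be a set of vertices and $e_1,\dots,e_\mu$ independent uniform oriented edges, with $|\mathbb U|,\mu\le C\sqrt L$. With probability at least $1-e^{-h+o(L)}$, the following holds. Whenever
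\[
(H-z)\phi=g+\sum_\alpha s_\alpha\cdot\delta_{e_\alpha},\qquad \operatorname{supp}g\subset\mathbb U,
\]
and $\theta\in(\C^2)^\mu$ satisfies $|\theta|_\Sigma\le1$ and $\max_\alpha|\theta_\alpha|\le L^{-\kappa}$, we have
\begin{equation}\label{e:ld}
\Bigl|\sum_\alpha\theta_\alpha\cdot\bigl(\phi(e_\alpha)-P_es_\alpha\bigr)\Bigr|\le\sqrt{\frac{2h}N}\,\|\phi\|+L^{-\kappa/20}\mathcal M,
\end{equation}
where $\mathcal M=\|g\|+\|s\|+(\sum_\alpha|\phi(e_\alpha)|^2)^{1/2}$. The term $o(L)$ is uniform in all the data.
\end{proposition}

In the proof, $\nu=\kappa/20$, so that $10\delta\le\nu\le1/100$. We fix a small $\eps>0$ and bound the failure probability by $e^{-(1-3\eps)h}$.

\subsection{Reduction to a quadratic form}

Call an edge $e$, and the array $\Psi(e)$, \emph{regular} if
\[
\Bigl\|\sum_ja_j\bigl(\Psi_j(e)\Psi_j(e)^T-\Sigma\bigr)\Bigr\|\le L^{-3\nu}\qquad\text{for }a=f,\ |f|,\ \gamma|f|^2 .
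\]
By \eqref{e:f}, a regular edge satisfies
\begin{equation}\label{e:reg}
\sum_j|f_j||\Psi_j(e)|^2\le C\log L,\qquad \sum_j|f_j|^2|\Psi_j(e)|^2\le C/\gamma .
\end{equation}
By \eqref{e:T2}, a uniform edge is irregular with probability at most $3\exp(-L^{1-7\nu})$.

Call $e_\alpha$ \emph{isolated} if it is at distance greater than $R$ from $\mathbb U$, from the short cycles and from the other $e_\beta$. If $k$ edges are not isolated, there is a set of at least $k/2$ of them, each of which is close to $\mathbb U$, to a short cycle, or to an $e_\beta$ outside the set. This has probability at most $2^\mu N^{-k/4}$. Thus, outside an event of probability $N^{-20}$, all but $2L^{8\nu}$ of the edges are regular and isolated.

Assume this, and suppose that \eqref{e:ld} fails. Rescale $\phi,g,s$ so that its right side equals $\sqrt{2h/N}$. Then $\|\phi\|\le1$ and $\sqrt N\mathcal M\le CL^{1/2+\nu}$. Let $b=\sqrt Ns$, and let $t$ be $\sqrt{2h}\,\theta$ times a phase, chosen so that
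\begin{equation}\label{e:viol}
\re\sum_\alpha t_\alpha\cdot\sqrt N\bigl(\phi(e_\alpha)-P_es_\alpha\bigr)>2h .
\end{equation}
Let $I$ be the set of $\alpha$ such that $e_\alpha$ is regular and isolated and $|b_\alpha|\le L^{1/2-10\nu}$. At most $CL^{22\nu}$ indices are not in $I$. By Cauchy--Schwarz, they contribute $O(L^{1-8\nu})$ to \eqref{e:viol}. The numbers $r_\alpha=|b_\alpha|+|t_\alpha|$, $\alpha\in I$, satisfy
\begin{equation}\label{e:r}
\max_\alpha r_\alpha\le CL^{1/2-10\nu},\qquad \|r\|\le CL^{1/2+\nu}.
\end{equation}

Define
\[
u_j=w_j+f_j\sum_{\alpha\in I}b_\alpha\cdot\Psi_j(e_\alpha),\qquad
w_j=f_j\Bigl(N\,\psi_j\cdot g+\sum_{\alpha\notin I}b_\alpha\cdot\Psi_j(e_\alpha)\Bigr).
\]
Then $u_j=(f_j/f_j^0)\,\psi_j\cdot\phi$, so $\|u\|\le1$. For $\alpha\in I$, \eqref{e:decomp} and isolation give
\[
\sqrt N\bigl(\phi(e_\alpha)-P_es_\alpha\bigr)=\sum_ju_j\Psi_j(e_\alpha)+O(L^{-17}).
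\]
For arbitrary real arrays $Y=(Y_\alpha)_{\alpha\in I}$, put $u_j(Y)=w_j+f_j\sum_\alpha b_\alpha\cdot Y_{\alpha j}$ and
\[
Q(Y)=\re\sum_{\alpha,j}u_j(Y)\,t_\alpha\cdot Y_{\alpha j}-(1+\eps)h\,\|u(Y)\|^2 .
\]
We have shown that $Y_\alpha=\Psi(e_\alpha)$ satisfies
\begin{equation}\label{e:event}
Q(Y)\ge(1-\eps)h-o(L),\quad \|u\|\le2,\quad\text{and for }\alpha\in I:\quad Y_\alpha\text{ is regular},\quad \Bigl|\sum_ju_jY_{\alpha j}\Bigr|\le CL^{1/2+\nu}.
\end{equation}
Because $|\cJ|\le CL^{330}$ and $|\Psi_j|\le CL^{150}$, both \eqref{e:r} and \eqref{e:event} survive rounding $b$, $t$ and $\sqrt Ng$ to a grid of mesh $L^{-1000}$. After rounding, $|t|_\Sigma^2\le2h+1$. There are only $\exp(C\sqrt L\log L)=e^{o(L)}$ choices of $I$ and of the rounded data. We fix one choice and condition on $(e_\alpha)_{\alpha\notin I}$, which fixes $w$. It remains to bound the probability of \eqref{e:event}.

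\subsection{Replacement by Gaussian vectors}

Let $Z_\alpha$, $\alpha\in I$, be independent copies of $Z$. For two arrays define
\[
\mathcal O(Y,Y')=\Bigl\|\sum_jf_jY_jY_j'^T\Bigr\|+\Bigl\|\sum_j\gamma|f_j|^2Y_jY_j'^T\Bigr\|.
\]

\begin{lemma}\label{l:overlap}
Fix a regular array $Y$. Let $Y_\beta$, $\beta\le\mu$, be independent, each distributed either as $Z$ or as $\Psi(e)\mathbf 1(e\text{ is regular})$. Then $\sum_\beta\mathcal O(Y,Y_\beta)^2\le L^{2\delta}$ with probability at least $1-N^{-20}$.
\end{lemma}

\begin{proof}
Let $X_\beta$ be the real or imaginary part of an entry of one of the two matrices. It is a linear functional of $Y_\beta$, with Gaussian variance at most $C/\gamma_0$ by \eqref{e:reg}. In the non-Gaussian case, \eqref{e:reg} also gives $|X_\beta|\le C\log L$, and \eqref{e:T1} gives $\P(|X_\beta|>s)\le C\exp(-c\gamma_0\min\{s^2,1\})$. In both cases, therefore, $\E\exp(c\gamma_0X_\beta^2/\log^2L)\le C$. The exponential Markov inequality bounds the probability in question by $C^{\mu+1}\exp(-cL^{1+\delta}/\log^2L)$.
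\end{proof}

Decompose
\[
Q=Q^\circ+\sum_\alpha D_\alpha(Y_\alpha),\qquad Q^\circ=\text{const}+\sum_\alpha\Lambda_\alpha(Y_\alpha)+\sum_{\alpha<\beta}K_{\alpha\beta}(Y_\alpha,Y_\beta).
\]
Here $\Lambda_\alpha$ is linear, $K_{\alpha\beta}$ is bilinear, and $D_\alpha$ is a quadratic form minus its Gaussian mean. Since $h/\gamma\le CL^\delta$, we have $|K_{\alpha\beta}|\le CL^\delta r_\alpha r_\beta\,\mathcal O(Y_\alpha,Y_\beta)$. By \eqref{e:r},
\begin{equation}\label{e:K}
\sum_{\beta\ne\alpha}\mathcal O(Y_\alpha,Y_\beta)^2\le L^{2\delta}\quad\Longrightarrow\quad L^\delta r_\alpha\sum_{\beta\ne\alpha}r_\beta\,\mathcal O(Y_\alpha,Y_\beta)=o(L^{1-8\nu}).
\end{equation}

\paragraph{Diagonal terms.} For regular arrays, $\sum|D_\alpha|\le CL^{\delta-3\nu}\|r\|^2=o(L)$. For Gaussian arrays, $\sum D_\alpha$ is a centered quadratic form. Its squared Hilbert--Schmidt norm is at most $CL^{2\delta}\sum r_\alpha^4/\gamma\le L^{1-17\nu}$, and its operator norm is at most $CL^\delta\max r_\alpha^2/\gamma\le L^{-19\nu}$. So it is $o(L)$ with probability at least $1-N^{-20}$.

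\paragraph{Linear terms.} We have
\[
\Lambda_\alpha(Y_\alpha)=\re\sum_jw_j\,t_\alpha\cdot Y_{\alpha j}-2(1+\eps)h\re\sum_j\bar w_jf_j\,b_\alpha\cdot Y_{\alpha j}.
\]
There is no useful a priori bound on $w$, so we substitute $w_j=u_j-f_j\sum_\beta b_\beta\cdot Y_{\beta j}$. On the event \eqref{e:event}, the terms containing $u$ are $O(L^{1-9\nu})$, by \eqref{e:reg} and \eqref{e:r}. So are the terms with $\beta=\alpha$. The others are controlled by Lemma~\ref{l:overlap} and \eqref{e:K}. Let $\mathsf E_\alpha$ be the set of regular edges $e$ with $|\Lambda_\alpha(\Psi(e))|\le L^{1-8\nu}$. Up to probability $N^{-19}$, the event \eqref{e:event} then implies
\[
e_\alpha\in\mathsf E_\alpha\ \text{ for all }\alpha\in I,\qquad Q^\circ>(1-2\eps)h .
\]

\paragraph{Replacement.} We use Lindeberg's method, applied to tail probabilities. Label $I=\{1,\dots,n\}$ and set
\[
p_k(T)=\P\bigl(e_\alpha\in\mathsf E_\alpha\text{ for all }\alpha>k,\ \ Q^\circ(Z_1,\dots,Z_k,\Psi(e_{k+1}),\dots,\Psi(e_n))>T\bigr).
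\]
Given all arrays except the $k$-th, $Q^\circ$ is a constant plus $v\cdot Y_k$ for a real array $v$. On the event defining $p_{k-1}$, Lemma~\ref{l:overlap} and \eqref{e:K} give $v\cdot\Psi(e_k)\le\Delta:=2L^{1-8\nu}$, up to probability $N^{-20}$. For every fixed $v$ and real $s$,
\[
\P\bigl(s<v\cdot\Psi(e)\le\Delta\bigr)\le L\,\P(v\cdot Z>s)+Ce^{-\gamma_0/2}\,\P(v\cdot Z>s-\Delta).
\]
Indeed, if $s\le\sqrt{\gamma_0}|v|_\Sigma$, the first term suffices, by \eqref{e:T1} and the lower bound $c(1+x)^{-1}e^{-x^2/2}$ for the Gaussian tail at $x\ge0$. For larger $s$, the left side is at most $Ce^{-\gamma_0/2}\mathbf 1(s<\Delta)$. Hence
\[
p_{k-1}(T)\le L\,p_k(T)+Ce^{-\gamma_0/2}p_k(T-\Delta)+N^{-20}.
\]
Iterate this $n$ times, noting that $(2L)^n=e^{o(L)}$. The terms with more than $40L^\delta$ shifts carry a factor $N^{-20}$. In the other terms the total shift is $o(L)$. Restoring the diagonal terms, we conclude that \eqref{e:event} has probability at most
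\begin{equation}\label{e:compare}
e^{o(L)}\Bigl[\P\bigl(Q(Z_1,\dots,Z_n)>(1-2\eps)h-o(L)\bigr)+N^{-19}\Bigr].
\end{equation}

\subsection{The Gaussian integral}

\begin{lemma}\label{l:integral}
Uniformly in $w$, we have $\E\exp Q(Z_1,\dots,Z_n)\le e^{o(L)}$.
\end{lemma}

\begin{proof}
Replace $b_\alpha,t_\alpha$ by $\Sigma^{1/2}b_\alpha,\Sigma^{1/2}t_\alpha$, so that the Gaussians become standard, and regard $b,t$ as vectors in $\C^{2n}$. With $\eps'=\eps/2$ we have $2(1+\eps)h\ge(1+\eps')\|t\|^2$. Put $k=b\cdot t$; then $|k|\le CL^{1+\nu}$.

The expectation factorizes over $j$. With $u=w_j+f_j\,b\cdot\omega$, the $j$-th factor is at most
\[
(2\pi)^{-n}\int_{\R^{2n}}\exp\Bigl(-\tfrac12\|\omega-ut\|^2-\tfrac{\eps'}2\|t\|^2|u|^2\Bigr)d\omega .
\]
The exponent is a nonpositive quadratic polynomial. Its homogeneous part is $-\frac12\omega^TB\omega$, where
\[
B=M^*M+\eps'\|t\|^2|f_j|^2\,\bar bb^T,\qquad M=I-f_jtb^T .
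\]
Whatever $w_j$ is, the integral is therefore at most $\det(\frac12(B+\bar B))^{-1/2}\le(\det B)^{-1/2}$, by concavity of $\log\det$. Since $\det M=1-kf_j$ and $b^TM=(1-kf_j)b^T$,
\[
\det B=|1-kf_j|^2+\eps'\|t\|^2\|b\|^2|f_j|^2\ge|1-kf_j|^2+\eps'|kf_j|^2 .
\]
Let $\Theta(v)=\frac12\log(|1-v|^2+\eps'|v|^2)+\re v$. It satisfies $|\nabla\Theta(v)|\le C|v|$ on $\C$. By \eqref{e:f},
\[
\log\E e^Q\le-\sum_{j\in\cJ}\Theta(kf_j)+\re\Bigl(k\sum_jf_j\Bigr)=-\sum_{j=1}^N\Theta(kf_j^0)+o(L).
\]

Define $z'=E+(\re k+\ii\gamma')/N$ by $\gamma'=((\gamma+\im k)^2+\eps'|k|^2)^{1/2}$. Then $\gamma'\ge c\gamma$, and $N(z'-z)=k+\ii y$ with $0\le y\le3|k|$. So \eqref{e:av} applies on the segment from $z$ to $z'$, and
\begin{align*}
\sum_{j=1}^N\Theta(kf_j^0)&=\log\Bigl|\frac{\det(H-z')}{\det(H-z)}\Bigr|+\re(km(z))=-N\re\int_z^{z'}m+\re(km(z))\\
&=y\im m_d(z)+O(|k|L^{-1/8})\ge-o(L).\qedhere
\end{align*}
\end{proof}

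By Markov's inequality, \eqref{e:compare} is at most $e^{-(1-2\eps)h+o(L)}$. Summing over the $e^{o(L)}$ choices of the data proves Proposition~\ref{p:ld}. \qed

\section{Local resampling}\label{s:resample}

Fix vertices $o,j$, and $z\in\mathcal D$ with $N\eta\le L^{300}$. For $\cG\in\bar\Omega$, let $\T$ be the ball of radius $\ell$ around $o$. Let $(l_\alpha,y_\alpha)$, $\alpha\le\mu$, be the edges leaving it, with $l_\alpha\in\T$; then $\mu\le d\sqrt L$. Set
\[
\phi=G(z)\delta_j,\qquad \cA_\alpha=\phi(y_\alpha)-\zeta\phi(l_\alpha).
\]

\begin{proposition}\label{p:resample}
Let $\eps>0$ and $L/4\le h\le10L$, and let $\cF$ be an event determined by the subgraph induced on $\T$. Outside a subset of probability at most $e^{-h+o(L)}\P(\cF)+2N^{-50}$, every graph in $\bar\Omega\cap\cF$ satisfies
\begin{equation}\label{e:resample}
|G_{oj}-P_{oj}|\le(\sigma_o+\eps)\sqrt{\frac{2h}N}\,\|\phi\|+L^{-1/200}(1+\|\phi\|_\infty).
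\end{equation}
\end{proposition}

\subsection{Propagation from the boundary}

The following deterministic lemma uses the standard passage from the adjacency operator to the non-backtracking operator.

\begin{lemma}\label{l:ball}
For $\cG\in\bar\Omega$ there is $W\in\C^\mu$ such that
\[
G_{oj}-P_{oj}=\frac{W\cdot\cA}{1-\zeta^2}+O(L^{-1/4}),\qquad \|W\|_\infty\le CL^{-1/4},\qquad \frac qd\|W\|^2\le\sigma_o^2+o(1).
\]
Moreover, $\|\phi\|_{\ell^2(\T)}\le C\ell^4(1+\|\cA\|)$.
\end{lemma}

\begin{proof}
For any oriented edge put $\cA(x,y)=\phi(y)-\zeta\phi(x)$. The equation $(H-z)\phi=\delta_j$ gives
\[
\phi(x)=m_d\delta_{xj}+\frac{\zeta}{1-\zeta^2}\sum_{y\sim x}\cA(x,y),\qquad
\cA(x,y)=m_{sc}\delta_{yj}+\zeta\sum_{w\sim y,\,w\ne x}\cA(y,w).
\]
Iterate the second identity along non-backtracking walks until they leave $\T$. The remainder tends to zero, since $\T$ has at most one cycle. For $i\in\T$ we obtain
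\begin{equation}\label{e:poisson}
\phi(i)=m_d\sum_{\omega:i\to j}\zeta^{|\omega|}+\frac1{1-\zeta^2}\sum_\alpha W_{i\alpha}\cA_\alpha,\qquad W_{i\alpha}=\sum_{\omega:i\to l_\alpha}\zeta^{|\omega|+1},
\end{equation}
where $\omega$ runs over non-backtracking walks in $\T$. Set $W_\alpha=W_{o\alpha}$. Walks from $o$ of length at most $\ell$ stay in $\T$, and $q^{-\ell/2}\le CL^{-1/4}$. This gives the first two claims.

Next, $\|W\|^2\le\sum q^{-(|\omega_1|+|\omega_2|)/2}$, summed over pairs of non-backtracking walks from $o$ that are stopped on leaving $\T$ and have the same last edge. Remove their longest common terminal segment $\omega'$. What remains forms a closed non-backtracking walk at $o$, of some length $n$, with a marked position. The first step of $\omega'$ has at most $d-2$ choices at each of the $n-1$ interior positions and $d-1$ choices at each end; if $n=0$ it has $d$ choices. Given this step, $\sum q^{-|\omega'|}\le1/q$, because the exit probabilities of a non-backtracking random walk sum to at most one. So the closed walk contributes at most $q^{-n/2}(d+n(d-2))/q=(d/q)\Xi(n)$. Lengths $n>R/100$ contribute $o(1)$, and the third claim follows.

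For the last claim, by \eqref{e:poisson} it suffices to bound the norm of the kernel $q^{-\dist_\T(x,y)/2}$ on $\T$ by $C\ell^4$. Let $K$ be the corresponding kernel of a breadth-first spanning tree rooted at $o$. Let $S_{xw}=q^{-\dist(x,w)/2}$ if $w$ is $x$ or an ancestor of $x$, and $S_{xw}=0$ otherwise. The entries of $S$ at a given distance form a matrix of norm at most $\sqrt{d/q}$, so $\|S\|\le C\ell$. Entrywise $K\le SS^T$, and hence $\|K\|\le C\ell^2$. If $\T$ has an additional edge, with adjacency matrix $B$, the kernel is entrywise at most $K+KBK$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:resample}}

Let $\cG\in\bar\Omega$ and $\Phi=\sqrt{2h/N}\|\phi\|$. By Markov's inequality, at least half of all tuples $(a_\alpha,x_\alpha)_{\alpha\le\mu}$ are generic and satisfy
\begin{equation}\label{e:markov}
\sum_\alpha\bigl(|\phi(a_\alpha)|^2+|\phi(x_\alpha)|^2\bigr)\le8\mu\|\phi\|^2/N .
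\end{equation}
Switch with such a tuple. By Lemma~\ref{l:switch}, the new graph $\cG'$ lies in $\bar\Omega$. It has the same ball $\T$, with boundary edges $(l_\alpha,a_\alpha)$, and it contains the edges $e_\alpha=(x_\alpha,y_\alpha)$. The unchanged vector $\phi$ satisfies
\[
(H'-z)\phi=g+\sum_\alpha s_\alpha\cdot\delta_{e_\alpha},\qquad
s_\alpha=\frac1{\sqrt q}\begin{pmatrix}\phi(y_\alpha)-\phi(a_\alpha)\\ \phi(x_\alpha)-\phi(l_\alpha)\end{pmatrix},
\]
where $g$ is supported on $\mathbb U=\{j\}\cup\{l_\alpha,a_\alpha:\alpha\le\mu\}$. The set $\mathbb U$ is determined by $\cG'$. With $v=(-\zeta,1)^T$, a direct computation gives
\[
v\cdot\bigl(\phi(e_\alpha)-P_es_\alpha\bigr)=\cA_\alpha,\qquad \frac{|v|_\Sigma^2}{|1-\zeta^2|^2}=\frac qd+o(1).
\]
By Lemma~\ref{l:ball} and \eqref{e:markov}, $\mathcal M\le C\ell^4(1+\|\cA\|)+o(\Phi)$.

Suppose that $\cG'\in\Omega'$, and that $(e_\alpha)$ satisfies the conclusion of Proposition~\ref{p:ld} in $\cG'$ for both values of $\kappa$. We claim that \eqref{e:resample} holds for $\cG$. Taking $\theta_\alpha=\chi_\alpha v$, we have
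\begin{equation}\label{e:flat}
|\chi\cdot\cA|\le(1+o(1))\Phi+C\ell^4L^{-\kappa/20}(1+\|\cA\|)\qquad\text{if }\ \|\chi\||v|_\Sigma\le1,\quad \|\chi\|_\infty\le\tfrac12L^{-\kappa}.
\end{equation}
First take $\kappa=1/400$. If $\|\cA\|\ge CL^{1/400}\|\phi\|_\infty$ with $C$ large, then $\chi=\bar\cA/(\|\cA\||v|_\Sigma)$ is admissible, and \eqref{e:flat} gives $\|\cA\|\le C(1+\Phi)$. So in all cases
\[
\|\cA\|\le C\bigl(1+\Phi+L^{1/400}\|\phi\|_\infty\bigr).
\]
Now take $\kappa=1/5$ and $\chi=W/((1-\zeta^2)(\sigma_o+\eps/2))$, which is admissible by Lemma~\ref{l:ball}. Then \eqref{e:flat} and Lemma~\ref{l:ball} give \eqref{e:resample}, as claimed.

It remains to count. Consider triples consisting of a graph, an ordering of the boundary edges of $\T$, and a tuple of $\mu$ oriented edges. The switching maps $(\cG,(l_\alpha,y_\alpha),(a_\alpha,x_\alpha))$ to $(\cG',(l_\alpha,a_\alpha),(e_\alpha))$. This map is injective, and it preserves $\mu$ and $\cF$. Let $\mathcal B\subset\bar\Omega\cap\cF$ be the set where \eqref{e:resample} fails. If $\cG\in\mathcal B$, then by the claim either $\cG'\in\bar\Omega\setminus\Omega'$, or $(e_\alpha)$ is exceptional for Proposition~\ref{p:ld}. Hence
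\[
\tfrac12\P(\mathcal B)\le\P(\bar\Omega\setminus\Omega')+2e^{-h+o(L)}\P(\cF),
\]
and \eqref{e:Omegap} completes the proof. \qed

\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $\eta\ge L^{300}/N$, both claims follow from \eqref{e:HY}. Assume that $N\eta\le L^{300}$. By the Ward identity, $\|G\delta_j\|^2=\im G_{jj}/\eta$.

Fix $z$, and apply Proposition~\ref{p:resample} with $h=10L$ to all $N^2$ pairs of vertices. On $\bar\Omega$, outside an event of probability $N^{-8+o(1)}$, the number $G_*=\max_{i,j}|G_{ij}|$ satisfies
\[
G_*\le C+C\sqrt{L^\delta G_*}+L^{-1/200}(1+G_*).
\]
Thus $G_*\le CL^\delta$, and the last term in \eqref{e:resample} is at most $L^{-2\delta}$. A second application of Proposition~\ref{p:resample}, with $h=tL$, proves (ii).

For (i), take a grid of mesh $L^{-400}/N$ in $\mathcal D\cap\{N\eta\le L^{300}\}$. It has $NL^{O(1)}$ points. Apply (ii) at each of them, with $t=2+2\eps$ for the diagonal entries and $t=3+2\eps$ for the others. The total failure probability, including that of $\bar\Omega$, is at most $N^{-c}$. On $\Omega$, the monotonicity of $\eta\im G_{ii}$ in $\eta$ and \eqref{e:HY} give
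\[
|\partial_zG_{ij}|\le\max_i\im G_{ii}/\eta\le CNL^{300},
\]
and $P$ is $\frac12$-H\"older. So the bounds extend from the grid to all $z$, with $L^{-2\delta}$ replaced by $L^{-\delta}$. Renaming $\eps$ gives \eqref{e:main}.
\end{proof}

\end{document}
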